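\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Diff}{\mathrm{Diff}_\omega(S)}

\begin{document}

\begin{center}
{\LARGE \bf The closing lemma for real-analytic\\[4pt] area-preserving surface diffeomorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $S$ be a closed surface with a real-analytic area form, and let $f$ be a real-analytic diffeomorphism of $S$ that preserves this form. Then $f$ is the uniform limit, on a complex neighborhood of $S$, of analytic area-preserving diffeomorphisms whose periodic orbits are dense and equidistributed, and all of whose hyperbolic periodic points have transverse homoclinic points. These properties are generic among analytic perturbations of $f$. If $f$ is Hamiltonian, or more generally rational, they also hold for almost every Hamiltonian perturbation. This carries the $C^\infty$ closing lemma for surfaces over to the analytic category, where perturbations cannot be localized.
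\end{abstract}

\section{Introduction and statements of the results}

Poincar\'e expected the periodic orbits of a typical conservative system to be dense in phase space \cite[\S 36]{poincare}, and its saddles to have homoclinic points (see \cite{xia} for a modern account). For area-preserving diffeomorphisms of a closed surface, these expectations were confirmed in the $C^1$ topology by Pugh and Robinson \cite{pughrob} and by Takens \cite{takens}. The $C^\infty$ results came much later. Generic density of periodic points was proved by Asaoka and Irie \cite{asaokairie} for Hamiltonian diffeomorphisms, following Irie's work on Reeb flows \cite{irie1}. The general case is due to Cristofaro-Gardiner, Prasad and Zhang \cite{cgpz} and to Edtmair and Hutchings \cite{eh}, see also \cite{cppz}, and Prasad \cite{prasad} improved density to equidistribution. Homoclinic points were found by Pixton \cite{pixton} on the sphere, by Oliveira \cite{oliveira} on the torus, and by Le Calvez and Sambarino \cite{lcs} in every genus.

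The systems that Poincar\'e had in mind are analytic, and the purpose of this paper is to prove these statements in that category. The $C^\infty$ closing lemma uses a perturbation supported in the open set where a periodic point is wanted, and no analytic perturbation has this form. Approximating the perturbed map by an analytic one gives no control of the perturbation on a complex neighborhood of the surface. The classical analytic genericity results, such as the Kupka--Smale theorems of Broer and Tangerman \cite{brota} and the theorems of Zehnder \cite{zehnder} and Genecand \cite{genecand} on homoclinic points near an elliptic point, start from periodic orbits that are already there. We know of no earlier analytic closing lemma for area-preserving surface diffeomorphisms.

The statements require some notation.

\vskip0.2truecm
{\bf Definitions.}

\begin{enumerate}
\item $S$ is a closed connected oriented real-analytic surface, analytically embedded in some $\R^N$, and $\omega$ is an analytic area form of total area $1$. We write $\Diff$ for the group of $C^\infty$ diffeomorphisms that preserve $\omega$, with the $C^\infty$ topology. A sequence of analytic diffeomorphisms {\it converges analytically} if all of them extend holomorphically to one neighborhood of $S$ in its complexification, and the extensions converge uniformly.

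\item Let $\E=C^\infty([0,1]\times S)$. For $H\in\E$, let $\varphi_H^t$ be the isotopy generated by the vector fields $X_{H_t}$, where $\omega(X_{H_t},\cdot)=dH_t$. For $f\in\Diff$ we put $f_H=f\circ\varphi_H^1$. Given $H,K\in\E$, we put
$$
K^H(x)=\int_0^1K(t,\varphi_H^t(x))\,dt,\qquad
\langle K\rangle=\int_0^1\!\!\int_SK_t\,\omega\,dt=\int_SK^H\omega .
$$

\item For $a\in H^1(S;\R)$, let $\eta_a$ be the harmonic representative of $a$ for the metric induced by $\R^N$. Let $\psi_a$ be the time-one map of the vector field $V_a$ given by $\omega(V_a,\cdot)=\eta_a$. It is analytic and preserves $\omega$.

\item The {\it mapping torus} of $f\in\Diff$ is $Y_f=([0,1]\times S)/\big((1,x)\sim(0,f(x))\big)$. The form $\omega$ induces a closed $2$-form $\omega_f$ on $Y_f$, and $f$ is {\it rational} if $[\omega_f]\in H^2(Y_f;\Q)$. All Hamiltonian diffeomorphisms are rational, and so are all area-preserving diffeomorphisms of the sphere that preserve orientation.

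\item A {\it periodic measure} of $f$ is the uniform probability measure on a periodic orbit. The periodic orbits of $f$ are {\it equidistributed} if the area measure belongs to the weak-$*$ closed convex hull of the periodic measures. In this case the periodic points are dense in $S$.

\item We say that $f$ has {\it property} (P) if
\begin{itemize}
\item[(P1)] its periodic orbits are equidistributed;
\item[(P2)] every hyperbolic periodic point has a transverse homoclinic point;
\item[(P3)] the transverse homoclinic points are dense in $S$.
\end{itemize}

\item A separable Banach space $\HH\subset\E$ is {\it admissible} if the inclusion is continuous and has dense image.

\item Let $H_0\in\E$, and let $(e_i)_{i\ge1}$ be a sequence that spans a dense subspace of $\E$ and satisfies $\sum_i\|e_i\|_{C^r}<\infty$ for every $r$. The family
$$
H_\xi=H_0+\sum_{i\geq 1}\xi_ie_i,\qquad \xi\in Q=[-1,1]^{\mathbb N},
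$$
is called a {\it brick}, after the Hilbert bricks of \cite{kalhunt}. ``Almost every $\xi$'' refers to the product of the uniform measures on $Q$.
\end{enumerate}

Our main theorem is the following.

\begin{theorem}\label{main}
Let $f\in\Diff$ and let $\HH$ be admissible. Then $f\circ\psi_a\circ\varphi_H^1$ has property {\rm (P)} for a residual set of pairs $(a,H)\in H^1(S;\R)\times\HH$. In particular, every analytic $f\in\Diff$ is the analytic limit of a sequence of analytic area-preserving diffeomorphisms with property {\rm (P)}.
\end{theorem}

{\bf Remark:} Transverse homoclinic points persist, so analytic area-preserving diffeomorphisms with a horseshoe form an open and dense set.

\vskip0.2truecm

The theorem also gives the closing lemma in its traditional pointwise form.

\begin{corollary}\label{point}
Let $f\in\Diff$ be analytic and let $x\in S$. Then $f$ is an analytic limit of analytic area-preserving diffeomorphisms for which $x$ is periodic. It is also such a limit of diffeomorphisms for which $x$ is a transverse homoclinic point.
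\end{corollary}

Two comments on the statement are in order. The parameter $a$ cannot be omitted: by local rigidity \cite{karal}, small Hamiltonian perturbations of a Diophantine translation of the torus are conjugate to that translation, so they have no periodic points. Also, (P3) refers to the homoclinic points of all the saddles together. We do not prove that the homoclinic points of one saddle are dense in its stable manifold.

What replaces localized perturbations is the next lemma. It holds in every linear one-parameter family, with no assumption on supports and no non-degeneracy assumption.

\begin{lemma}\label{key}
Let $f\in\Diff$ be rational and let $H,K\in\E$. Then, for Lebesgue almost every $\tau\in\R$,
$$
\sup\left\{\int K^{H+\tau K}\,d\mu\ :\ \mu\text{ is a periodic measure of }f_{H+\tau K}\right\}\ \ge\ \langle K\rangle .
$$
\end{lemma}

Its proof uses the spectral invariants of \cite{cgpz,eh} as a black box. The idea of differentiating spectral invariants along a family, and comparing the result with a Weyl law, is due to Marques, Neves and Song \cite{mns}. It was brought to dynamics by Irie \cite{irie2} and used for surface maps by Prasad \cite{prasad}. Those works obtain $C^\infty$-generic statements. Here the comparison is turned into an inequality at almost every parameter, for one direction $K$ at a time, and the directions are combined only at the end, by convex separation. This works with any dense set of directions, and it gives a measure-theoretic statement from which Theorem \ref{main} will be deduced.

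\begin{theorem}\label{ae}
Let $f\in\Diff$ be rational and let $(H_\xi)$ be a brick. Then $f_{H_\xi}$ has property {\rm (P)} for almost every $\xi$.
\end{theorem}

Thus property (P) is prevalent, in the sense of \cite{hsy}, among the Hamiltonian perturbations of a rational map. The last result is the autonomous case of Lemma \ref{key}.

\begin{theorem}\label{flow}
Let $f\in\Diff$ be rational, and let $\varphi_k^\tau$ be the Hamiltonian flow of a function $k\in C^\infty(S)$. For almost every $\tau\in\R$ and every $c<\int_Sk\,\omega$, the map $f\circ\varphi_k^\tau$ has a periodic orbit on which the average of $k$ is larger than $c$.
\end{theorem}

For example, given a non-empty open set $U\subsetneq S$, Weierstrass' theorem provides a polynomial $k$ with $\int_Sk\,\omega>\max_{S\setminus U}k$. For this single polynomial, $f\circ\varphi_k^\tau$ has a periodic point in $U$ for almost every $\tau$. The strong closing lemmas of \cite{irie1,cgpz,eh} take $k\ge0$ supported in $U$.

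Section 2 collects the results that we quote and the auxiliary facts that we need. The statements above are proved in Section 3.

\section{Preliminaries}

\subsection{Mapping tori}

Fix a smooth non-decreasing function $\beta:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. For $H\in\E$, the function $\widehat H(t,x)=\beta'(t)H(\beta(t),x)$ is smooth on $Y_f$. It generates the isotopy $\varphi_H^{\beta(t)}$, and $\int_{Y_f}\widehat H\,\omega_f\wedge dt=\langle H\rangle$. The vector field $R_H=\partial_t+X_{\widehat H_t}$ spans the kernel of $\omega_f+d\widehat H\wedge dt$, and its return map to $\{0\}\times S$ is $f_H$. If $\alpha$ is the closed orbit of $R_H$ that corresponds to a periodic orbit $\mathcal O$ of $f_H$, then
\begin{equation}\label{sums}
\int_\alpha dt=\#\mathcal O,\qquad \int_\alpha\widehat K\,dt=\sum_{x\in\mathcal O}K^H(x)\quad\text{for all }K\in\E .
\end{equation}
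An {\it orbit set} of $R_H$ is a finite sum $\alpha$ of closed orbits with positive integer coefficients. Its {\it degree} is $\int_\alpha dt$.

We will also use the following identity. Given $H\in\E$ and $k\in C^\infty(S)$, let $K_t=k\circ(\varphi_H^t)^{-1}$. The isotopy $\varphi_H^t\circ\varphi_k^{st}$ is generated by $H+sK$. Hence
\begin{equation}\label{compose}
f_{H+sK}=f_H\circ\varphi_k^s\qquad\text{and}\qquad K^H=k .
\end{equation}

\begin{lemma}\label{rational}
For every $f\in\Diff$, the classes $a$ such that $f\circ\psi_a$ is rational are dense in $H^1(S;\R)$.
\end{lemma}

{\it Proof.} Let $\psi_a^t$ be the flow of $V_a$. The map $(t,x)\mapsto(t,\psi_a^{\beta(t)}(x))$ induces a diffeomorphism from $Y_{f\circ\psi_a}$ to $Y_f$, which carries $\omega_{f\circ\psi_a}$ to $\omega_f+\beta'(t)\,\eta_a\wedge dt$. The class of this form is $[\omega_f]+\delta(a)$, where $\delta$ is, up to sign, the first map of the Wang exact sequence
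$$
H^1(S)\longrightarrow H^2(Y_f)\longrightarrow H^2(S)\longrightarrow0 .
$$
The last arrow is zero because $f$ preserves orientation, and the sequence is defined over $\Q$. As $S$ has area $1$, some rational class on $Y_f$ has the same restriction to $S$ as $[\omega_f]$. This class equals $[\omega_f]+\delta(a_0)$ for some $a_0\in H^1(S;\R)$. So $f\circ\psi_a$ is rational for every $a\in a_0+H^1(S;\Q)$. $\qed$

\subsection{Spectral invariants}

The next theorem collects the continuity, the spectrality and the Weyl law of the spectral invariants of periodic Floer homology. It is proved in \cite{cgpz}, and also in \cite{eh} together with \cite{cppz}. In those papers the reference term $\int_{\gamma_n}\widehat H\,dt$ is written separately; we have included it in $c_n(H)$.

\begin{quoted}\label{pfh}
Let $f\in\Diff$ be rational. There exist $1$-cycles $\gamma_n$ in $Y_f$, of degrees $d_n=\int_{\gamma_n}dt\to+\infty$, and functions $c_n:\E\to\R$ with the following properties.
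\begin{itemize}
\item[\rm (i)] $|c_n(H)-c_n(H')|\le d_n\max|\widehat H-\widehat{H'}|$ for all $H,H'\in\E$.
\item[\rm (ii)] For each $H\in\E$ there are an orbit set $\alpha$ of $R_H$ and an integral $2$-chain $Z$, with $\partial Z=\alpha-\gamma_n$, such that
$$
c_n(H)=\int_Z\omega_f+\int_\alpha\widehat H\,dt .
$$
\item[\rm (iii)] $\displaystyle\lim_{n\to\infty}\frac{c_n(H)-c_n(H')}{d_n}=\langle H-H'\rangle$ for all $H,H'\in\E$.
\end{itemize}
\end{quoted}

Note that the orbit set in (ii) has degree $d_n$.

\subsection{Transversality without localized perturbations}

Consider the following conditions on a map $g\in\Diff$.
\begin{itemize}
\item[(G1)] If $x$ has period $q$, no eigenvalue of $Dg^q(x)$ is a root of unity. In particular, $x$ is hyperbolic or elliptic.
\item[(G2)] All intersections between stable and unstable manifolds of hyperbolic periodic points are transverse.
\item[(G3)] At every elliptic periodic point, the first Birkhoff coefficient of the return map is non-zero.
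\end{itemize}

The proof of the next proposition follows Robinson \cite{robinson}. As in \cite{brota}, localized Hamiltonians are only used to check that a derivative is surjective, and they are then replaced by elements of a dense subspace.

\begin{proposition}\label{ks}
For every $f\in\Diff$ and every brick $(H_\xi)$, the map $f_{H_\xi}$ satisfies {\rm (G1)}, {\rm (G2)} and {\rm (G3)} for almost every $\xi$.
\end{proposition}

{\it Proof.} We start with a general remark. Let $\Theta(H,p)$ be a smooth map, defined on an open set of pairs, where $H\in\E$ and $p$ belongs to a finite-dimensional manifold. Assume that $\Theta$ takes values in a finite-dimensional manifold and is transverse to a submanifold $W$. Then $\Theta(H_\xi,\cdot)$ is transverse to $W$ for almost every $\xi$.

Indeed, the derivative of $\Theta$ in a direction $K\in\E$ depends linearly and continuously on $K$, and the $e_i$ span a dense subspace. So, at each $(\xi,p)$ with $\Theta(H_\xi,p)\in W$, there is $m$ such that the derivative with respect to $(\xi_1,\dots,\xi_m,p)$ is already transverse to $W$. The same $m$ works in a neighborhood of $(\xi,p)$, and countably many such neighborhoods suffice. In each of them, fix the coordinates $\xi_i$ with $i>m$, apply the parametric transversality theorem to $(\xi_1,\dots,\xi_m)$, and then use Fubini's theorem. This proves the remark.

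\vskip0.1truecm
{\it Conditions} (G1) {\it and} (G3). Fix $q\geq1$, and let $J$ be the manifold of $3$-jets of local diffeomorphisms of $S$ that preserve $\omega$. Let $\Theta(H,x)\in J$ be the $3$-jet of $f_H^q$ at $x$, on the open set where $x,f_H(x),\dots,f_H^{q-1}(x)$ are distinct. Take $k$ supported in a small disk around $x$ that misses the other $q-1$ points, and take $K$ as in \eqref{compose}. For small $s$ we have $f_{H+sK}^q=f_H^q\circ\varphi_k^s$ near $x$. Every $3$-jet at $x$ of a divergence-free vector field is the jet of some $X_k$ of this kind, and varying $x$ moves the source of the jet. So $\Theta$ is a submersion.

The jets whose source and target coincide form a submanifold of codimension $2$ in $J$. Inside it, the jets that violate (G1) or (G3) lie in a countable union of submanifolds of positive codimension. These have codimension at least $3$ in $J$, while $\dim S=2$. By the remark, for almost every $\xi$ the map $\Theta(H_\xi,\cdot)$ misses all of them. Now let $q$ vary.

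\vskip0.1truecm
{\it Condition} (G2). Locally in $H$, a hyperbolic periodic point has a smooth continuation, and its invariant manifolds have parametrizations that depend smoothly on $H$. Countably many such local families describe all hyperbolic periodic points of all the maps $f_H$. Consider an unstable manifold $u_H:\R\to S$ from one family and a stable manifold $v_H:\R\to S$ from another, possibly the same. We claim that $\Theta(H,r,r')=(u_H(r),v_H(r'))$ is transverse to the diagonal of $S\times S$.

Suppose that $x=u_H(r)=v_H(r')$. If $x$ is periodic, the two curves are transverse at $x$. Otherwise $x$ is isolated in the closure of its orbit. Take $k$ supported in a disk around $x$ that misses the rest of this closure, with $X_k(x)$ transverse to the stable curve. When $f_H$ is replaced by $f_H\circ\varphi_k^s$, a short unstable arc through $x$ does not move, while a short stable arc through $x$ is replaced by its image under $\varphi_k^{-s}$. By \eqref{compose}, this proves the claim, and the remark gives (G2) for almost every $\xi$. $\qed$

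\subsection{Elliptic points and homoclinic intersections}

We need the following case of the theorem of Le Calvez and Sambarino \cite{lcs}.

\begin{quoted}\label{homoclinic}
Let $g\in\Diff$ satisfy {\rm (G1)} and {\rm (G2)} and have infinitely many periodic points. Assume that every neighborhood of an elliptic periodic point $z$ contains a closed disk around $z$ whose boundary consists of finitely many arcs of the stable and unstable manifolds of a hyperbolic periodic point. Then every hyperbolic periodic point of $g$ has a transverse homoclinic point.
\end{quoted}

The hypothesis on elliptic points is usually obtained by a further perturbation \cite{zehnder}. The next lemma, a standard consequence of the theory of twist maps, shows that no perturbation is needed.

\begin{lemma}\label{disk}
Let $g\in\Diff$ satisfy {\rm (G1)}, {\rm (G2)} and {\rm (G3)}, and let $U$ be a neighborhood of an elliptic periodic point $z$. Then $U$ contains a hyperbolic periodic point $z'$, and a closed disk around $z$ bounded by finitely many arcs of $W^s(z')$ and $W^u(z')$.
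\end{lemma}

{\it Proof.} Let $F$ be the return map of $z$. By (G1) and (G3), in Birkhoff's polar coordinates $F$ is a monotone twist map on a punctured disk around $z$, which we may take inside $U$. By Moser's theorem \cite{moser}, this punctured disk contains two invariant circles around $z$ with different rotation numbers. Let $A$ be the invariant annulus between them, and fix a rational number $\ell/m$ strictly between the two rotation numbers.

By Aubry--Mather theory \cite{bangert}, $A$ contains minimizing periodic points with rotation number $\ell/m$. They are fixed by $F^m$, and by (G1) there are finitely many of them, say $z_1,\dots,z_j$ in their cyclic order. In the universal cover of $A$, each of their lifts is joined to the next one by a heteroclinic orbit of the corresponding lift of $F^m$ (see \cite{bangert} again). By (G3) and Moser's theorem, elliptic periodic points of $g$ are Lyapunov stable, so no other orbit converges to one of them. Hence the $z_i$ are hyperbolic.

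Follow $W^u(z_i)$ from $z_i$ to a point of the heteroclinic orbit, and then follow $W^s(z_{i+1})$ to $z_{i+1}$, with indices modulo $j$. The concatenation of these arcs is a homotopically non-trivial closed curve in the interior of $A$. By (G2), consecutive arcs, slightly extended, cross transversally, and the $z_i$ are homoclinically related for $F^m$. By the $\lambda$-lemma, each extended unstable arc is a $C^1$ limit of arcs of $W^u(z_1)$, and each extended stable arc is a $C^1$ limit of arcs of $W^s(z_1)$. So $A$ contains a homotopically non-trivial closed curve made of finitely many arcs of $W^u(z_1)$ and $W^s(z_1)$. By (G2), the union of these arcs is a finite graph. It therefore contains a homotopically non-trivial simple closed curve, which bounds the required disk. Take $z'=z_1$. $\qed$

\vskip0.2truecm

Let $\G\subset\Diff$ be the set of maps that satisfy (G1), (G2), (G3) and (P1).

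\begin{proposition}\label{gdelta}
The set $\G$ is a $G_\delta$ subset of $\Diff$, and all its elements have property {\rm (P)}.
\end{proposition}

{\it Proof.} Fix a distance that induces the weak-$*$ topology on probability measures. For $n\ge4$, let $\G_n$ be the set of maps such that:
\begin{itemize}
\item at periodic points of period at most $n$, no eigenvalue of the return map is a root of unity of order at most $n$, and the elliptic ones have non-zero first Birkhoff coefficient;
\item the closed stable and unstable arcs of radius $n$ centered at the hyperbolic points of period at most $n$ meet transversally;
\item some finite convex combination of periodic measures, carried by non-degenerate orbits, is at distance less than $1/n$ from the area measure.
\end{itemize}
Each $\G_n$ is open, and $\G=\bigcap_n\G_n$.

Let $g\in\G$. By (P1) its periodic points are dense, so there are infinitely many. Lemma \ref{disk} and Theorem \ref{homoclinic} give (P2). Lemma \ref{disk} also shows that every elliptic periodic point is a limit of hyperbolic ones, so the hyperbolic periodic points are dense. By (P2), each of them is a limit of transverse homoclinic points. This gives (P3). $\qed$

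\section{Proofs}

\subsection{Proof of Lemma 1}

Fix $f$ and $K$, and let $c_n$, $d_n$ and $\gamma_n$ be given by Theorem \ref{pfh}. For $H\in\E$, put
$$
M_n(H)=\sup\int K^H\,d\mu ,
$$
where $\mu$ ranges over the periodic measures of $f_H$ of period at most $d_n$. Such measures exist by (ii), and $|M_n(H)|\le\max|K|$.

The function $M_n$ is upper semicontinuous on $\E$. Indeed, suppose that $H_j\to H$, that $f_{H_j}^q(x_j)=x_j$ with $q\le d_n$, and that $x_j\to x$. Then $f_H^q(x)=x$, and the average of $K^{H_j}$ on the orbit of $x_j$ tends to the average of $K^H$ on the orbit of $x$.

\begin{proposition}\label{derivative}
Assume that $f_H$ satisfies {\rm (G1)} and that $u(\tau)=c_n(H+\tau K)$ is differentiable at $0$. Then $u'(0)\le d_nM_n(H)$.
\end{proposition}

{\it Proof.} By (G1), for each $q\le d_n$ the fixed points of $f_H^q$ are non-degenerate. So they are finite in number, and for small $\tau$ the fixed points of $f_{H+\tau K}^q$ are exactly their smooth continuations. It follows that, for small $\tau$, the orbit sets of $R_{H+\tau K}$ that are homologous to $\gamma_n$ form finitely many smooth families $\alpha_j(\tau)$.

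For each $j$, choose an integral chain with boundary $\alpha_j(0)-\gamma_n$. Adding to it the cylinders swept out by $\alpha_j$ between the parameters $0$ and $\tau$, we get a chain $Z_j(\tau)$ with boundary $\alpha_j(\tau)-\gamma_n$. Define the smooth functions
$$
A_j(\tau)=\int_{Z_j(\tau)}\omega_f+\int_{\alpha_j(\tau)}(\widehat H+\tau\widehat K)\,dt .
$$
Any other choice of chain changes $A_j(\tau)$ by an element of the group $\Gamma$ of periods of $\omega_f$ on integral $2$-cycles. As $f$ is rational, $\Gamma$ is a discrete subgroup of $\R$.

By (ii), for each small $\tau$ we have $u(\tau)=A_j(\tau)+\lambda$ for some $j$ and some $\lambda\in\Gamma$. Since $u$ is continuous and $\Gamma$ is discrete, only finitely many pairs $(j,\lambda)$ occur. One of them occurs along a sequence of non-zero values of $\tau$ tending to $0$, and hence also at $0$. For this pair, $u'(0)=A_j'(0)$.

Write $\alpha=\alpha_j(0)$, and let $V$ be the velocity of the family $\alpha_j(\tau)$ at $\tau=0$, which is a vector field along $\alpha$. By Stokes' theorem,
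$$
A_j'(0)=\int_\alpha\iota_V\big(\omega_f+d\widehat H\wedge dt\big)+\int_\alpha\widehat K\,dt .
$$
The first integral vanishes, because $\alpha$ is tangent to the kernel of $\omega_f+d\widehat H\wedge dt$. The orbit set $\alpha$ has degree $d_n$, so by \eqref{sums} the second integral is $d_n$ times a convex combination of averages of $K^H$ on periodic orbits of period at most $d_n$. It is therefore at most $d_nM_n(H)$. $\qed$

\begin{proposition}\label{integrated}
For every $H\in\E$, every $n$ and all $\tau_0<\tau_1$,
\begin{equation}\label{ineq}
c_n(H+\tau_1K)-c_n(H+\tau_0K)\le d_n\int_{\tau_0}^{\tau_1}M_n(H+\tau K)\,d\tau .
\end{equation}
\end{proposition}

{\it Proof.} Suppose first that $f_{H+\tau K}$ satisfies (G1) for almost every $\tau$. By (i), the function $\tau\mapsto c_n(H+\tau K)$ is Lipschitz, so it is the integral of its derivative. Proposition \ref{derivative}, applied at almost every $\tau$, gives \eqref{ineq}.

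For a general $H$, take a brick $(H_\xi)$ with $H_0=H$, contained in a prescribed neighborhood of $H$. For each $\tau$, the family $(H_\xi+\tau K)$ is a brick, so by Proposition \ref{ks} the map $f_{H_\xi+\tau K}$ satisfies (G1) for almost every $\xi$. Since (G1) is a Borel condition, Fubini's theorem gives a $\xi$ for which it holds at almost every $\tau$. Hence there is a sequence $H_j\to H$ in $\E$ such that \eqref{ineq} holds for each $H_j$.

Let $j\to\infty$. The left side converges by (i). As $M_n$ is bounded and upper semicontinuous, Fatou's lemma gives
$$
\limsup_{j\to\infty}\int_{\tau_0}^{\tau_1}M_n(H_j+\tau K)\,d\tau\le\int_{\tau_0}^{\tau_1}M_n(H+\tau K)\,d\tau .
$$
So \eqref{ineq} holds for $H$. $\qed$

\vskip0.2truecm

We can now finish the proof of the lemma. Put $M=\sup_nM_n$. This is a bounded Borel function on $\E$. Since $d_n\to\infty$, the number $M(H+\tau K)$ is the supremum that appears in the statement. Replace $M_n$ by $M$ in \eqref{ineq}, divide by $d_n$ and let $n\to\infty$. By (iii),
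$$
(\tau_1-\tau_0)\,\langle K\rangle\le\int_{\tau_0}^{\tau_1}M(H+\tau K)\,d\tau\qquad\text{for all }\tau_0<\tau_1 .
$$
By the Lebesgue differentiation theorem, $M(H+\tau K)\ge\langle K\rangle$ for almost every $\tau$. $\qed$

\subsection{Proof of Theorem 2}

We show that $f_{H_\xi}\in\G$ for almost every $\xi$, which is enough by Proposition \ref{gdelta}. In view of Proposition \ref{ks}, it only remains to check (P1). For a continuous function $k$ on $S$, put
$$
\Phi_\xi(k)=\sup\left\{\int k\,d\mu:\ \mu\text{ is a periodic measure of }f_{H_\xi}\right\}-\int_Sk\,\omega .
$$

Let $\mathcal D$ be the countable set of finite linear combinations of the $e_i$ with rational coefficients. Fix a non-zero $K=\sum_{i\le m}v_ie_i$ in $\mathcal D$, and consider
$$
E_K=\{\xi\in Q:\ \Phi_\xi(K^{H_\xi})<0\}=\{\xi\in Q:\ M(H_\xi)<\langle K\rangle\},
$$
where $M$ is the function associated with $K$ in the previous subsection. This is a Borel set. Let $v=(v_1,\dots,v_m,0,0,\dots)$. Since $H_{\xi+\tau v}=H_\xi+\tau K$, Lemma \ref{key} shows that $E_K$ meets every line parallel to $v$ in a set of length zero. The measure on $Q$ is the product of normalized Lebesgue measure on the first $m$ coordinates with a measure on the others. So $E_K$ has measure zero, by Fubini's theorem.

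Fix $\xi$ outside all the sets $E_K$. The linear map $K\mapsto K^{H_\xi}$ does not increase the uniform norm, and by \eqref{compose} it maps $\E$ onto $C^\infty(S)$. As $\mathcal D$ is dense in $\E$, the functions $K^{H_\xi}$ with $K\in\mathcal D$ are dense in $C^0(S)$. The functional $\Phi_\xi$ is continuous for the uniform norm and non-negative on these functions. Hence $\Phi_\xi(k)\ge0$ for every continuous $k$.

If the area measure were not in the weak-$*$ closed convex hull of the periodic measures of $f_{H_\xi}$, the Hahn--Banach theorem would give a continuous $k$ with $\Phi_\xi(k)<0$. So (P1) holds. $\qed$

\subsection{Proof of Theorem 1}

The map $(a,H)\mapsto f\circ\psi_a\circ\varphi_H^1$ is continuous from $H^1(S;\R)\times\HH$ to $\Diff$. By Proposition \ref{gdelta}, the preimage of $\G$ is a $G_\delta$ set on which (P) holds. We show that it is dense.

By Lemma \ref{rational}, it is enough to approximate a pair $(a,H_0)$ for which $f\circ\psi_a$ is rational. Given $\varepsilon>0$, take a dense sequence in $\HH$ and multiply its terms by positive constants, so as to obtain a sequence $(e_i)$ with $\sum_i\|e_i\|_{\HH}<\varepsilon$. Since $\HH$ is admissible, $H_\xi=H_0+\sum_i\xi_ie_i$ is a brick, contained in the $\varepsilon$-ball of $\HH$ around $H_0$. The proof of Theorem \ref{ae}, applied to $f\circ\psi_a$, shows that $f\circ\psi_a\circ\varphi^1_{H_\xi}\in\G$ for almost every $\xi$. This proves the first assertion.

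For the second one, fix $R>2+\max_{z\in S}|z|$. Consider the real power series in the variables $(t,z)\in\R\times\R^N$ such that
$$
\Big\|\sum_\nu b_\nu\,(t,z)^\nu\Big\|:=\sum_\nu|b_\nu|\,R^{|\nu|}<\infty .
$$
Let $\HH$ be the space of their restrictions to $[0,1]\times S$, with the quotient norm. It is a separable Banach space, continuously included in $\E$. It contains the restrictions of all polynomials, which are dense in $\E$. So $\HH$ is admissible, and by the first assertion there are pairs $(a_j,H_j)\to(0,0)$ such that $f_j=f\circ\psi_{a_j}\circ\varphi_{H_j}^1$ has property (P).

The vector fields $V_{a_j}$ and $X_{(H_j)_t}$ extend holomorphically to a complex neighborhood of $S$ that does not depend on $j$ or $t$, and they tend to zero uniformly there. Hence their time-one maps converge analytically to the identity. If $f$ is analytic, the maps $f_j$ are analytic and converge analytically to $f$. $\qed$

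\subsection{Proofs of Corollary 1 and Theorem 3}

Let $f_j\to f$ be the sequence just constructed. By (P1), respectively (P3), there are periodic points, respectively transverse homoclinic points, $x_j$ of $f_j$ with $x_j\to x$. Choose two coordinate functions $k,k'$ of $\R^N$ whose restrictions to $S$ have independent differentials at $x$. By the inverse function theorem, for large $j$ there are $s_j,s_j'\to0$ such that $h_j=\varphi_k^{s_j}\circ\varphi_{k'}^{s_j'}$ sends $x$ to $x_j$. The maps $h_j$ preserve $\omega$, and both they and their inverses converge analytically to the identity. So $h_j^{-1}\circ f_j\circ h_j$ converges analytically to $f$, and $x$ is a periodic point, respectively a transverse homoclinic point, of this map. This proves Corollary \ref{point}.

For Theorem \ref{flow}, apply Lemma \ref{key} with $H=0$ and $K(t,x)=k(x)$. Then $f_{\tau K}=f\circ\varphi_k^\tau$ and $\langle K\rangle=\int_Sk\,\omega$. Moreover $K^{\tau K}=k$, because $k$ is constant along its own flow. The inequality of the lemma is then exactly the statement of the theorem. $\qed$

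\end{document}
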